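# Abelian varieties over $\overline{\mathbb Q}$ attain the generic minimal genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the very general $g$-dimensional abelian variety is not a quotient of any member of a given family of abelian varieties. Tsimerman proved that the same is then true of most $g$-dimensional abelian varieties over $\overline{\mathbb Q}$, provided the members of the family have dimension at most $2g-1$. We remove this restriction. Consequently, for most abelian varieties over $\overline{\mathbb Q}$ the least dimension of a dominating Jacobian equals its very general value, which exceeds $g(g-1)/2$ for $g\ge4$. The main ingredient is a height bound for fibres of an abelian scheme that contain a rigid abelian subvariety. It also gives new cases of the Zilber–Pink conjecture.

## 1. Introduction

For a complex abelian variety $A$, let $\gamma(A)$ be the least genus of a smooth connected projective curve whose Jacobian surjects onto $A$. Let $\gamma_g$ be its value on the very general principally polarized abelian variety (ppav) of dimension $g$. Pirola [Pi] proved that $\gamma_g>g(g-1)/2$ for $g\ge4$. The ppavs with $\gamma(A)<\gamma_g$ lie in a countable union of proper subvarieties of the moduli space. A priori this union could contain every algebraic point.

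### Previous results

For $g\ge4$, abelian varieties over $\overline{\mathbb Q}$ with $\gamma(A)>g$ exist by Chai–Oort [CO] and Tsimerman [T1]. Masser–Zannier [MZ] showed that most abelian varieties have this property, and Shankar–Tsimerman [ST] gave another existence proof.

The strongest result known to us is due to Tsimerman [T3]. It says that if the very general $g$-dimensional ppav is not a quotient of a member of a family of $(g+h)$-dimensional ppavs, **and $h<g$**, then most $g$-dimensional ppavs over $\overline{\mathbb Q}$ are not either. This excludes Jacobians of dimension at most $2g-1$. (For $g=4$ the bound must be read as $6$, since $\gamma_4=7$.) As explained in [T3], at $h=g$ the method meets a problem of Frey–Mazur type.

### New results

Fix $\overline{\mathbb Q}\subset\mathbb C$. Let $\mathcal A_g$ be the moduli space over $\overline{\mathbb Q}$ of ppavs with symplectic level $3$ structure. Statements about the coarse space without level follow by pulling back. A *family* is a projective abelian scheme $\mathcal B\to V$ over a possibly reducible variety over $\overline{\mathbb Q}$. Its fibres are the $B_v$ for $v\in V(\mathbb C)$.

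Let $S\subset\mathcal A_g$ be an irreducible locally closed subvariety of dimension $k\ge1$. Assume that $S$ is Hodge generic, that is, contained in no proper special subvariety. Let $\phi:S\to\mathbb P^k$ be a quasi-finite morphism, with $S$ and $\phi$ defined over $\overline{\mathbb Q}$. Put
$$S(T)=\{s\in S(\overline{\mathbb Q}):\phi(s)\in\mathbb P^k(\mathbb Q),\ H(\phi(s))\le T\}.$$
These points have bounded degree, and $\#S(T)\asymp T^{k+1}$. A property holds for *almost all* $s$ if it fails for only $O(T^{k+1/2}\log T)$ points of $S(T)$. For $S$ open in $\mathcal A_g$, this is the notion of "most" in [T3], with a power saving added.

**Theorem 1.** *Let $\mathcal B\to V$ be a family of any relative dimension. Suppose that the very general member of $S$ is not a quotient of a fibre of $\mathcal B$. Then for almost all $s$, the abelian variety $A_s$ is not a quotient of a fibre of $\mathcal B$.*

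**Corollary 2.** *Let $S$ be open in $\mathcal A_g$. Then $\gamma(A_s)=\gamma_g$ for almost all $s$. In particular, for $g\ge4$ there are $g$-dimensional abelian varieties over $\overline{\mathbb Q}$ that are not quotients of any Jacobian of dimension at most $g(g-1)/2$.*

The first assertion is optimal, since every simple $A$ has $\gamma(A)\le\gamma_g$. We do not determine $\gamma_g$, but any lower bound for it now holds over $\overline{\mathbb Q}$ as well.

There is also a statement with no hypothesis on the family. Say that a homomorphism $f:A_s\to B_v$ *deforms* if the following holds. For every small neighbourhood $\Omega$ of $v$ in $V(\mathbb C)$ and all $s'\in\mathcal A_g(\mathbb C)$ sufficiently near $s$, there is $v'\in\Omega$ such that the parallel transport of $f$ on $H_1$ is a homomorphism $A_{s'}\to B_{v'}$.

**Theorem 3.** *Let $S$ be open in $\mathcal A_g$ and let $\mathcal B\to V$ be any family. For almost all $s$, every homomorphism from $A_s$ to a fibre of $\mathcal B$ deforms.*

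The proofs rest on a height bound. Call an abelian subvariety $C\subset B_v$ *rigid* if $v$ is isolated among the nearby $v'$ for which the parallel transport of the inclusion is a homomorphism $C\to B_{v'}$. Here $C$ is kept fixed. Let $h_F$ be the stable Faltings height and put $h=\max(1,h_F)$. Let $\chi(C)$ be the Euler characteristic of the polarizing line bundle restricted to $C$.

**Theorem 4.** *For every principally polarized family $\mathcal B\to V$ there is a constant $c$ such that*
$$h(B_v)\le c\,\bigl(h(C)+\log\chi(C)\bigr)$$
*for all $v\in V(\overline{\mathbb Q})$ and all nonzero rigid abelian subvarieties $C\subset B_v$.*

This controls the height of the complementary factor, which was not available in [T3]. It also has the following application.

**Theorem 5.** *Let $1\le g\le n$, and let $V\subset\mathcal A_n$ be an irreducible Hodge generic subvariety over $\overline{\mathbb Q}$ with*
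$$0<\dim V<\dim\mathcal A_n-\dim\mathcal A_{n-g}.$$
*Neither of the following sets is Zariski dense in $V$:*

*(a) the set of $v$ such that $B_v$ has a given $g$-dimensional abelian variety $A/\overline{\mathbb Q}$ as a quotient;*

*(b) the set of $v$ such that $B_v$ has a CM quotient of dimension at least $g$.*

The case $g=n$ is known [Or, T2]. Part (b) for $(n,g)=(2,1)$ is the "$E\times\mathrm{CM}$" case of the Zilber–Pink conjecture. It was proved by Daw–Orr [DO] under a boundary condition, and unconditionally in the recent preprint [OAI]. We claim no novelty for these cases.

**Origin of the methods.** The overall strategy is that of Pila–Zannier, as used in [MZ, T3]. Theorem 4 combines Griffiths' semipositivity of the Hodge bundle with Bost's formula [Bo] for the Arakelov degree of a Lie algebra. Deriving a height inequality from a nondegenerate semipositive form is an idea from work of Habegger and of Dimitrov–Gao–Habegger [DGH]. The deformation argument in §6 is of the kind used for typical Hodge loci in [BKU, KU].

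## 2. Conventions and quoted results

The letter $c$ denotes positive constants that depend only on the fixed data and may change from line to line.

For $\tau$ in the Siegel space $\mathbb H_n$ put
$$\Pi_\tau=(1_n\ \ \tau),\qquad \Xi_\tau=\begin{pmatrix}-\tau\\ 1_n\end{pmatrix},\qquad F_\tau=\ker\Pi_\tau=\operatorname{im}\Xi_\tau\subset\mathbb C^{2n}.$$
The ppav $\mathbb C^n/\Pi_\tau\mathbb Z^{2n}$ has Hodge filtration $F_\tau$ on $H_1$. Its Riemann form is $\|z\|^2=z^*(\operatorname{Im}\tau)^{-1}z$. An integer matrix $f$ is a homomorphism from the ppav of $\sigma$ to that of $\tau$ if and only if $\Pi_\tau f\,\Xi_\sigma=0$.

For an abelian subvariety $C$ put $F_C=F_\tau\cap H_1(C,\mathbb C)$. Thus $C\subset B_v$ is rigid exactly when $v$ is isolated in $\{v':F_C\subset F_{\tau(v')}\}$. This germ is the reduced germ, at the inclusion, of the scheme $\underline{\rm Hom}_V(C\times V,\mathcal B)$. The number $\chi(C)$ is the volume of $C$ for the Riemann form.

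For a homomorphism $f$ of ppavs, $|f|$ denotes its operator norm for the Riemann forms. Then $|f|^2$ is the largest eigenvalue of the endomorphism $f^\dagger f$, so $|f|\ge1$ if $f\neq0$. We write $B^A$ for the sum of the images of all homomorphisms $A\to B$.

Let $\pi:\mathbb H_n\to\mathcal A_n(\mathbb C)$ be the uniformization. Fix an open fundamental set $\mathcal F$ that is a finite union of $\mathrm{Sp}_{2n}(\mathbb Z)$-translates of a Siegel set. We use the same letters in all dimensions and for products. "Definable" refers to $\mathbb R_{\rm an,exp}$. The map $\pi|_{\mathcal F}$ is definable [PS].

We use the following results.

**(F)** [Fa] The height $h_F$ is additive in products and bounded below in each dimension. It changes by at most $\frac12\log m$ under an isogeny of degree $m$. Up to $\overline{\mathbb Q}$-isomorphism, there are finitely many ppavs of given dimension with bounded height and bounded degree of definition.

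**(MW)** [MW1] Let $A,B$ be ppavs of bounded dimension over a number field of degree $d$. Then ${\rm Hom}_{\overline{\mathbb Q}}(A,B)\otimes\mathbb Q$ is spanned by homomorphisms with $|f|\le c(d\,h(A)h(B))^c$. This is the bound for the Rosati discriminant of ${\rm End}(A\times B)$, combined with Minkowski's second theorem.

**(ML)** (Masser's matrix lemma; see [Au].) Suppose $\tau\in\mathcal F$ represents a ppav $B$ defined over a number field of degree $d$. Then the Gram matrix of the Riemann metric on $\mathbb Z^{2n}$ and its inverse have entries of size at most $c(d\,h(B))^c$.

For the next two results, $X=\pi(D)$ is a special subvariety of a product of spaces $\mathcal A_{n_i}$, where $D$ is a connected Shimura subdomain. For irreducible $Y\subset X$, let $\langle Y\rangle$ be the smallest weakly special subvariety containing $Y$. Put $\delta(Y)=\dim\langle Y\rangle-\dim Y$.

**(AS)** [MPT, Theorem 1.1] Let $\Gamma\subset D$ be an irreducible analytic germ and $Y$ the Zariski closure of $\pi(\Gamma)$. Then $\delta(Y)\le\dim\Gamma^{\rm Zar}-\dim\Gamma$.

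**(DR)** [DR, Proposition 6.3; unconditional by (AS)] Let $W\subset X$ be closed and irreducible. Call a closed irreducible $Y\subset W$ *weakly optimal* if every strictly larger closed irreducible subvariety of $W$ has larger $\delta$. There are finitely many Shimura subdomains $D'\subset D$, with splittings $D'=D'_1\times D'_2$, such that each weakly optimal $Y$ has $\langle Y\rangle=\pi(\{x_1\}\times D'_2)$ for one of them. The splittings come from decompositions over $\mathbb Q$ of the adjoint generic Mumford–Tate group of $D'$.

**(HP)** [HP, Corollary 7.2] Let $Z_p\subset\mathbb R^a\times\mathbb R^b$ be a definable family, and fix $\kappa\ge1$ and $\varepsilon>0$. There is a constant $c$, independent of $p$ and of $T\ge1$, with the following property. Consider the points $(y,z)\in Z_p$ for which the coordinates of $y$ are algebraic of degree at most $\kappa$ and multiplicative height at most $T$. If they have more than $cT^\varepsilon$ distinct values of $z$, then $Z_p$ contains a continuous path $(y(t),z(t))$ with $y$ semialgebraic and $z$ nonconstant.

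## 3. The height bound

**Lemma 3.1.** *Let $\Omega$ be a complex manifold. Let $\tau:\Omega\to\mathbb H_n$ and $P:\Omega\to M_{n\times r}(\mathbb C)$ be holomorphic, with $P$ of rank $r$ everywhere. Put $Q=(\operatorname{Im}\tau)^{-1}$. Let $u(y)\subset\overline{F_{\tau(y)}}$ be the subspace that $\Pi_{\tau(y)}$ maps isomorphically onto $\operatorname{im}P(y)$. Then*
$$\psi=\log\det(P^*QP)$$
*is plurisubharmonic. It is strictly plurisubharmonic wherever the smooth map $u:\Omega\to{\rm Gr}(r,\mathbb C^{2n})$ is an immersion.*

*Proof.* Since $\Pi_\tau\Xi_{\bar\tau}=2iQ^{-1}$, the space $u$ is the column span of $N=\Xi_{\bar\tau}QP$. Restrict to a holomorphic disc and put
$$\Theta=\tau'/2i,\qquad R=P'-\Theta QP,\qquad R_1=\Theta^*QP,\qquad M=P^*QP.$$
As $\tau$ is symmetric, $\partial Q=-Q\Theta Q$ and $\bar\partial Q=-Q\Theta^*Q$. Hence
$$\partial(QP)=QR,\quad \bar\partial(QP)=-QR_1,\quad \partial M=P^*QR,\quad \bar\partial\partial M=R^*QR+R_1^*QR_1.$$
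Put $\Lambda=M^{-1}P^*QR$ and $R_0=R-P\Lambda$. Then
$$\bar\partial\partial\psi=\operatorname{tr}\bigl(M^{-1}\bar\partial\partial M-M^{-1}\bar\partial M\,M^{-1}\partial M\bigr)=\operatorname{tr}\bigl(M^{-1}(R_0^*QR_0+R_1^*QR_1)\bigr)\ge0.$$
If this vanishes at a point, then $R_0=R_1=0$ there. At that point
$$\partial N=\Xi_{\bar\tau}QR=N\Lambda,\qquad \bar\partial N=\begin{pmatrix}2iR_1\\0\end{pmatrix}-\Xi_{\bar\tau}QR_1=0.$$
So $du$ vanishes on the tangent plane of the disc. ∎

### Proof of Theorem 4

Fix $r=\dim C$. Let ${\rm Gr}\to V$ be the Grassmann bundle of $r$-planes in ${\rm Lie}(\mathcal B/V)$. Let $\Sigma\subset{\rm Gr}(\overline{\mathbb Q})$ be the set of points $(v,{\rm Lie}\,C)$ with $C$ rigid.

Let $Y\subset{\rm Gr}$ be closed and irreducible, of positive dimension, with $\Sigma\cap Y$ Zariski dense in $Y$. By Noetherian induction, it suffices to prove the inequality for the points of $\Sigma$ in some dense open subset of each such $Y$.

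**Step 1: an integral model.** Gabber's lemma [De1] says that an abelian scheme, after a proper surjective base change, extends to a semi-abelian scheme over a compactification of the base. Together with Chow's lemma and resolution of singularities in characteristic zero, it provides:

- a number field $K$ and an integral flat projective $\mathcal O_K$-scheme $\mathcal Y$, with smooth geometrically connected generic fibre $\bar Y$;
- a normal crossings divisor $E\subset\bar Y$ and a dominant quasi-finite morphism $Y'=\bar Y\setminus E\to Y$;
- a semi-abelian scheme $\mathcal G\to\mathcal Y$ extending the pullback of $\mathcal B$ to $Y'$;
- a subbundle $\mathcal L\subset{\rm Lie}\,\mathcal G$, with locally free quotient, extending the tautological subbundle.

For the last item, pass to the closure in the Grassmann bundle of ${\rm Lie}\,\mathcal G$ before resolving the generic fibre.

Choose a smooth Hermitian metric $|\cdot|_0$ on ${\rm Lie}\,\mathcal G$ over $\mathcal Y(\mathbb C)$. Let $\lambda\ge2$ be an archimedean Weil function for $E$. The metric $\|\cdot\|$ given by the Riemann form has logarithmic growth relative to the semi-abelian extension ([Mu, Theorem 3.1]; [FC, Chapters IV and VI]). That is,
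$$\lambda^{-c}|\cdot|_0\le\|\cdot\|\le\lambda^c|\cdot|_0.\tag{1}$$

**Step 2: $\det\mathcal L^\vee$ is big on $\bar Y$.** The local weights of the metric induced by $\|\cdot\|$ on $\det\mathcal L^\vee$ are the functions $\psi$ of Lemma 3.1. So they are plurisubharmonic on $Y'(\mathbb C)$.

Near $E=\{z_1\cdots z_a=0\}$, (1) gives $\psi\le c\log\lambda$. For $\varepsilon>0$, the function $\psi+\varepsilon\log|z_1\cdots z_a|$ is therefore locally bounded above, and it extends plurisubharmonically. On a small polydisc it is bounded by its maximum on the distinguished boundary, which avoids $E$. Letting $\varepsilon\to0$ shows that $\psi$ itself is locally bounded above, so it extends too. The curvature is thus a closed positive current on $\bar Y(\mathbb C)$ representing $c_1(\det\mathcal L^\vee)$.

We show that it is strictly positive somewhere. Choose $y_0\in Y'(\mathbb C)$ above a point $(v,{\rm Lie}\,C)\in\Sigma$. On a small neighbourhood $\Omega$ of $y_0$, let $\tau$ be the period map and $u$ the map of Lemma 3.1. Note that $u(y_0)=\overline{F_C}$. Consider the complex analytic set
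$$\mathcal I=\{(y,U,U')\in\Omega\times{\rm Gr}(r,\mathbb C^{2n})^2:\ \Pi_{\tau(y)}U=0,\ \ \Pi_{\tau(y)}U'\subset\mathcal L_y\}.$$
It contains $(y,\overline{u(y)},u(y))$ for every $y\in\Omega$.

Suppose $(y,F_C,\overline{F_C})\in\mathcal I$ with $y$ near $y_0$. By rigidity, the first condition forces $y$ to lie above $v$. The second then gives $\mathcal L_y={\rm Lie}\,C$. Since $Y'\to{\rm Gr}$ is quasi-finite, $y=y_0$.

So $(y_0,F_C,\overline{F_C})$ is isolated in its fibre of $\mathcal I\to{\rm Gr}(r,\mathbb C^{2n})^2$. By semicontinuity of fibre dimension, the same holds for all nearby points of $\mathcal I$. Hence $u$ has discrete fibres near $y_0$. By the constant rank theorem, $u$ is an immersion on a nonempty open set. The curvature is strictly positive there by Lemma 3.1.

By Boucksom [Bou, Theorem 1.2], the volume of a line bundle is at least $\int\omega_{\rm ac}^{\dim\bar Y}$ for any closed positive current $\omega$ in its Chern class. Here $\omega_{\rm ac}$ is the absolutely continuous part. Hence $\det\mathcal L^\vee$ is big.

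Fix an ample Weil height $h_{\bar Y}\ge2$. By Kodaira's lemma, on a dense open subset of $Y'$ we have
$$h_{\bar Y}(y)\le c\,h_{\det\mathcal L^\vee}(y)+c.\tag{2}$$

**Step 3: arithmetic degrees.** Let $y\in Y'(L)$ lie above $(v,{\rm Lie}\,C)\in\Sigma$, where $L\supset K$ is a number field over which $C$ is defined. Extend $y$ to an $\mathcal O_L$-point of $\mathcal Y$. Write $\widehat\deg$ for the Arakelov degree with respect to $\|\cdot\|$, divided by $[L:\mathbb Q]$.

The mean of $\lambda$ over the complex embeddings of $y$ is at most $c\,h_{\bar Y}(y)$. So (1) and the concavity of the logarithm give
$$\bigl|h_{\det\mathcal M^\vee}(y)+\widehat\deg\,y^*\mathcal M\bigr|\le c\log h_{\bar Y}(y)\qquad\text{for }\mathcal M=\mathcal L\text{ and }\mathcal M={\rm Lie}\,\mathcal G.\tag{3}$$

The scheme $y^*\mathcal G$ is the connected Néron model of $B_v$. In particular $B_v$ and $C$ are semistable. Let $\mathcal C$ be the connected Néron model of $C$. At every complex place, the $L^2$-norm of an invariant top form on $C$ equals $\chi(C)^{1/2}$ times its norm for the Riemann form, up to a constant depending only on $r$. This gives Bost's formula
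$$-\widehat\deg\,{\rm Lie}\,\mathcal C=h_F(C)+\tfrac12\log\chi(C)+O(1).\tag{4}$$
The same formula for $B_v$, together with (3), shows that $h(B_v)\le c\,h_{\bar Y}(y)$.

The inclusion of $C$ extends to a homomorphism $\mathcal C\to y^*\mathcal G$. Since $y^*\mathcal L$ is saturated, this embeds ${\rm Lie}\,\mathcal C$ in $y^*\mathcal L$ with finite index. Thus $\widehat\deg\,y^*\mathcal L\ge\widehat\deg\,{\rm Lie}\,\mathcal C$. By (3) and (4),
$$h_{\det\mathcal L^\vee}(y)\le h_F(C)+\tfrac12\log\chi(C)+c\log h_{\bar Y}(y).$$
Combining this with (2) and absorbing the last term gives $h_{\bar Y}(y)\le c(h(C)+\log\chi(C))$. Since $h(B_v)\le c\,h_{\bar Y}(y)$, the theorem follows. ∎

## 4. Small homomorphisms

**Lemma 4.1.** *Let $f:A'\to B$ be a nonzero homomorphism of ppavs of bounded dimension over $\overline{\mathbb Q}$, with image $C$. Then*
$$h(C)+\log\chi(C)\le h(A')+c\log(2|f|).$$

*Proof.* Put $r=\dim C$, $C'=f^\dagger f(A')$ and $C''=(\ker f)^0$. The subvarieties $C'$ and $C''$ are orthogonal complements in $A'$.

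The group $C'\cap C''$ lies in the kernel of the isogeny $f^\dagger f|_{C'}$, so its order $m$ is at most $|f|^{4r}$. The isogeny $C'\times C''\to A'$ has degree $m$, so $\chi(C')\chi(C'')=m$.

Let $m'$ be the degree of the isogeny $f:C'\to C$. Comparing volumes gives
$$m'\chi(C)\le|f|^{2r}\chi(C')\le|f|^{6r}.$$
Finally, (F) gives $h_F(C)\le h_F(A')-h_F(C'')+\frac12\log(mm')$ and $h_F(C'')\ge-c$. ∎

**Proposition 4.2.** *Fix $g$ and a principally polarized family $\mathcal B\to V$ of relative dimension $n$. Let $A$ be a $g$-dimensional ppav and $v\in V(\overline{\mathbb Q})$. Suppose that the ppavs $A$ and $B_v$ are defined over a number field of degree $d$, and that $B_v^A$ is nonzero and rigid. Then*
$$h(B_v)\le c\,(h(A)+\log d).$$
*Moreover, $B_v^A$ is the image of a homomorphism $f:A^n\to B_v$ whose integer matrix, for period matrices of $A$ and $B_v$ in $\mathcal F$, has entries of size at most $c(d\,h(A))^c$.*

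*Proof.* The images of the homomorphisms in (MW) generate $B_v^A$, and at most $n$ of them are needed. They give $f:A^n\to B_v$ with image $B_v^A$ and $|f|\le c(d\,h(A)h(B_v))^c$. Theorem 4 and Lemma 4.1 yield
$$h(B_v)\le c\bigl(h(A)+\log d+\log h(B_v)\bigr).$$
This proves the first assertion. It follows that $|f|\le c(d\,h(A))^c$, and (ML) then bounds the matrix of $f$. ∎

## 5. Critical subvarieties

A *split variety* is a closed irreducible subvariety $W\subset\prod_{i\in I}\mathcal A_{n_i}$ over $\overline{\mathbb Q}$, with $I$ finite and nonempty, satisfying two conditions:

- the smallest special subvariety containing $W$ is a product $X=\prod X_i$;
- the generic Mumford–Tate group of each $X_i$ has $\mathbb Q$-simple adjoint group.

Such a $W$ carries a family $\mathcal B=\prod\mathcal B_i$ of relative dimension $n=\sum n_i$. For $J\subset I$, a subscript $J$ denotes projection to the factors in $J$, and $J^c=I\setminus J$. Let $W_J$ be the closure of the projection of $W$. It is split if $J\neq\emptyset$, and $W_\emptyset$ is a point.

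Write $X=\pi(D)$ with $D=\prod D_i$. The variety $X$ is smooth at its Hodge generic points, because only one translate of $D$ passes through a lift of such a point. We may therefore choose a smooth dense open subset $W^\circ\subset W$, defined over $\overline{\mathbb Q}$, such that:

- $W^\circ$ lies in the smooth locus of $X$;
- $W^\circ$ avoids $\pi(D')$ for each $D'\ne D$ in the finite list given by (DR);
- for each $J$, all nonempty fibres of $W^\circ\to W_J$ have dimension $\dim W-\dim W_J$.

These conditions persist when $W^\circ$ is shrunk. When working at a point $x\in\pi^{-1}(W^\circ)$, we take $D$ to be the translate through $x$. Then $D$ coincides with $\pi^{-1}(X)$ near $x$.

**Lemma 5.1.** *Let $\Gamma\subset\pi^{-1}(W^\circ)$ be an irreducible analytic germ at $x$ of positive dimension. There is $J\subsetneq I$ such that $\Gamma_J=\{x_J\}$ and*
$$\dim\Gamma\le\dim\Gamma^{\rm Zar}-\dim X_{J^c}+\dim W-\dim W_J.$$

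*Proof.* Let $Y$ be the Zariski closure of $\pi(\Gamma)$. Choose a maximal closed irreducible $Y'$ with $Y\subset Y'\subset W$ and $\delta(Y')\le\delta(Y)$. It is weakly optimal and meets $W^\circ$, so its subdomain in (DR) is $D$ itself.

Since the factors are $\mathbb Q$-simple, $\langle Y'\rangle=\{\pi(x_J)\}\times X_{J^c}$ for some $J$. We have $J\ne I$ because $\dim Y'>0$. Also $\dim Y'\le\dim W-\dim W_J$. By (AS),
$$\dim\Gamma^{\rm Zar}-\dim\Gamma\ge\delta(Y')\ge\dim X_{J^c}-\dim W+\dim W_J.\qquad∎$$

An *incident pair* $(\Phi,x)$ consists of a complex matrix $\Phi$ with $2n$ rows and a point $x\in\pi^{-1}(W^\circ)$ such that $\Pi_{x_i}\Phi_i=0$ for all $i$. Here $\Phi_i$ is the block of $2n_i$ rows belonging to the $i$-th factor. For such a pair put
$$e_i=\dim X_i-\dim_{x_i}\{\tau\in\pi^{-1}(X_i):\Pi_\tau\Phi_i=0\},\qquad \Delta_J=\dim W_J-\sum_{i\in J}e_i.$$
Thus $\Delta_J$ is the expected dimension of the locus that $\Phi$ cuts out in $W_J$, and $\Delta_\emptyset=0$. Call the pair *critical* if
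$$\Delta_I<0\qquad\text{and}\qquad\Delta_J\ge0\ \text{ for all }J\subsetneq I.$$

**Lemma 5.2.** *Let $(\Phi,x)$ be an incident pair with $\Delta_J\ge0$ for all $J\subsetneq I$. Let $\mathcal T\ni\Phi$ be a complex algebraic set of matrices of dimension at most $t$. There is an analytic germ $R$ at $x$ with*
$$\dim R\le\max(0,\ t+\Delta_I)$$
*that contains $\tau$ for every incident pair $(\Phi',\tau)$ sufficiently near $(\Phi,x)$ with $\Phi'\in\mathcal T$.*

*Proof.* The domain $D_{J^c}$ is open in its Zariski closure in the space of tuples of symmetric matrices. For $J\subsetneq I$, consider the algebraic set
$$\{(\Phi',\tau)\in\mathcal T\times D_{J^c}^{\rm Zar}:\ \Pi_{\tau_i}\Phi'_i=0\text{ for all }i\in J^c\}.$$
Its fibre over $\Phi$ has dimension $\dim X_{J^c}-\sum_{i\in J^c}e_i$ at $x_{J^c}$. Take the irreducible components through $(\Phi,x_{J^c})$, and let $Z_J$ be the Zariski closure of their projection to $D_{J^c}^{\rm Zar}$. Then
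$$\dim Z_J\le t+\dim X_{J^c}-\sum_{i\in J^c}e_i.$$

Let $R$ be the germ at $x$ of
$$\{\tau\in\pi^{-1}(W^\circ):\tau_{J^c}\in Z_J\text{ for all }J\subsetneq I\}.$$
It has the required containment property. Let $\Gamma$ be a component of $R$ of positive dimension, and take $J$ from Lemma 5.1. Then $\Gamma\subset\{x_J\}\times Z_J$, and that lemma gives
$$\dim\Gamma\le t+\Delta_I-\Delta_J\le t+\Delta_I.\qquad∎$$

For matrices of a fixed size, let ${\rm Crit}$ be the set of critical pairs $(\Phi,x)$ with $x\in\mathcal F$. It is definable, since $\mathcal F$ is open and local dimension is definable in families.

**Lemma 5.3.** *Fix $\kappa$, $\varepsilon>0$ and the sizes of the matrices below. Let $P$ be a complex matrix and $T\ge1$. Consider the points $x$ such that $(MP,x)\in{\rm Crit}$ for some matrix $M$ with algebraic entries of degree at most $\kappa$ and multiplicative height at most $T$. There are at most $cT^\varepsilon$ such points, with $c$ independent of $P$.*

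*Proof.* Apply (HP) to the real and imaginary parts of $(M,x)$, with parameter $P$. If the bound fails, we obtain a continuous path $(\Phi(t),x(t))$ in ${\rm Crit}$ with $\Phi$ semialgebraic and $x$ nonconstant. The complex Zariski closure of the path $\Phi$ has dimension at most $1$. Since $1+\Delta_I\le0$ at every point of the path, Lemma 5.2 shows that $x$ is locally constant. This is a contradiction. ∎

Let $w=\pi(x)\in W^\circ(\mathbb C)$, and let $C=\prod C_i\subset B_w$ be a product of abelian subvarieties of the factors. For example, $B_w^A$ is such a product. Define $e_i$, $\Delta_J$ and criticality for $C$ by using any matrix $\Phi$ with column span $F_C$. We record three facts.

1. A critical $C$ is nonzero. It is rigid by Lemma 5.2 with $t=0$.
2. If a critical $C$ has a model over $\overline{\mathbb Q}$, then $w$ is algebraic. Indeed, the inclusion is an isolated point of $\underline{\rm Hom}_W(C\times W,\mathcal B)$, a scheme locally of finite type over $\overline{\mathbb Q}$.
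3. Let $K$ be a number field over which $W^\circ$, the $X_i$ and the universal families are defined. Then criticality is invariant under ${\rm Gal}(\overline{\mathbb Q}/K)$. Indeed, $\dim X_i-e_i$ is the local dimension of $\underline{\rm Hom}_{X_i}(C_i\times X_i,\mathcal B_i)$ at the inclusion.

**Proposition 5.4.** *Let $A$ be a $g$-dimensional ppav over a number field $L\supset K$ of degree $d$, with period matrix $\sigma\in\mathcal F$. Suppose that $B_w^A$ is critical at a point $w\in W^\circ(\mathbb C)$. Then $w$ is algebraic, and*
$$[L(w):L]\le c\,d\,h(A),\qquad h(B_w)\le c\,(h(A)+\log d).$$
*Moreover, there are $x\in\mathcal F$ above $w$ and a nonzero integer matrix $f$, with entries of size at most $c(d\,h(A))^c$, such that $(f\,\Xi_\sigma^{\oplus n},x)\in{\rm Crit}$.*

*Proof.* As a quotient of $A^n$, the variety $B_w^A$ has a model over $\overline{\mathbb Q}$. So $w$ is algebraic. Put $N=[L(w):L]$.

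At each of the $N$ conjugates $w'$ of $w$ over $L$, the subvariety $B_{w'}^A$ is critical, hence rigid. Choose $x'\in\mathcal F$ above $w'$. Proposition 4.2 gives an integer matrix $f'$, with entries of size at most $c(Nd\,h(A))^c$, such that $(f'\Xi_\sigma^{\oplus n},x')\in{\rm Crit}$.

Lemma 5.3, with $P=\Xi_\sigma^{\oplus n}$ and $\varepsilon$ small, gives $N\le c(Nd\,h(A))^{1/2}$. So $N\le c\,d\,h(A)$. The remaining assertions now follow from Proposition 4.2. ∎

## 6. Homomorphisms that do not deform

A ppav $A$ of dimension $g$ is *Hodge generic* if its Mumford–Tate group ${\rm MT}(A)$ is ${\rm GSp}_{2g}$.

**Lemma 6.1.** *Let $A$ be Hodge generic and $B$ any complex abelian variety. There is a homomorphism $\rho:{\rm Sp}_{2g}\to{\rm MT}(B)^{\rm der}$ over $\mathbb Q$ such that $f\circ a=\rho(a)\circ f$ on $H_1$, for all $f\in{\rm Hom}(A,B)$ and $a\in{\rm Sp}_{2g}$.*

*Proof.* The surjection ${\rm MT}(A\times B)^{\rm der}\to{\rm Sp}_{2g}$ of semisimple groups splits on Lie algebras over $\mathbb Q$. It therefore has a section, since ${\rm Sp}_{2g}$ is simply connected. Let $\rho$ be this section followed by the projection to ${\rm MT}(B)^{\rm der}$. The identity holds because homomorphisms $A\to B$ are equivariant for ${\rm MT}(A\times B)$. ∎

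**Proposition 6.2.** *For every family $\mathcal B\to V$ there are finitely many split varieties $W$, with open subsets $W^\circ$ as in §5, such that:*

*(i) every fibre over each $W^\circ$ is an isogeny factor of a fibre of $\mathcal B$;*

*(ii) if $A$ is Hodge generic and some homomorphism $A\to B_v$ does not deform, then $B_w^A$ is critical at some point $w$ of some $W^\circ$.*

*Proof.* A homomorphism that deforms after a base change of $V$ also deforms over $V$. By induction on $\dim V$, it is therefore enough to treat $v$ in a dense open subset of an irreducible $V$. We may shrink $V$, pass to finite étale covers, and replace $\mathcal B$ by an isogenous family.

So assume that $V$ is smooth and that the monodromy lies in the generic Mumford–Tate group $G$ [An]. This group acts on the rational homology $H$ of a very general fibre.

**Step 1: splitting the family.** The Hodge cocharacter projects nontrivially to exactly the noncompact simple factors of $G^{\rm ad}_{\mathbb R}$. By the minimality of $G$, every $\mathbb Q$-simple factor of $G^{\rm der}$ has at least one noncompact real factor. The cocharacter has only two weights on $H_{\mathbb C}$. Hence, as observed by Satake and Deligne, at most one noncompact factor acts nontrivially on any irreducible constituent of $H_{\mathbb C}$.

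Let $G_i$, for $i\in I$, be the $\mathbb Q$-simple factors of $G^{\rm der}$ that have no compact real factor. Let $H_i$ be the sum of the nontrivial irreducible $G_i$-submodules of $H$.

Every other $\mathbb Q$-simple factor $G'\neq G_i$ acts trivially on $H_i$. Otherwise a geometric factor of $G'$ and one of $G_i$ would both act nontrivially on some irreducible constituent of $H_{\overline{\mathbb Q}}$. After a Galois conjugation the first factor is noncompact, and the second always is. This is impossible.

We obtain a $G$-stable decomposition $H=H_0\oplus\bigoplus_{i\in I}H_i$, where all the $G_i$ act trivially on $H_0$. It gives an isogeny $\mathcal B\sim\mathcal B_0\times\prod_{i\in I}\mathcal B_i$.

Take $\rho$ from Lemma 6.1 for $A$ and $B_v$, and use ${\rm MT}(B_v)\subset G$. The projection of $\rho$ to a compact real factor of $G^{\rm ad}$ is trivial. Since $\rho$ is defined over $\mathbb Q$, its projection to the whole $\mathbb Q$-simple factor containing that real factor is trivial. So $\rho$ acts trivially on $H_0$, and ${\rm Hom}(A,B_{0,v})=0$. We may thus discard $\mathcal B_0$. If $I$ is empty, there is nothing more to prove.

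After a cover and isogenies, each $\mathcal B_i$ is principally polarized with level $3$ structure. Let $W$ be the closure of the image of $V$ in $\prod\mathcal A_{n_i}$. Each $G_i$ acts only on $H_i$, so $W$ is split.

Our list consists of the $W_J$ for $\emptyset\ne J\subset I$. Choose each $W_J^\circ$ inside the image of $V$, which gives (i). Then shrink $V$ so that it maps into every $W_J^\circ$ and so that $V\to W^\circ$ is smooth.

**Step 2: the two cases.** Let $w=\pi(x)\in W^\circ$ be the image of $v$. Put $C=B_w^A$, and form the numbers $\Delta_J$ for $C$.

Suppose that some $\Delta_J$ is negative, and take a minimal such $J$. Then $B_{w_J}^A=\prod_{i\in J}C_i$ is critical for $W_J$, as required in (ii).

Suppose instead that all $\Delta_J\ge0$. We show that every $f:A\to B_w$ deforms over $W^\circ$. By smoothness it then deforms over $V$, which finishes the proof.

Let $G$ now denote the generic Mumford–Tate group of $D$. Let $Z$ be a component of maximal dimension, namely $\dim X-\sum e_i$, of the germ $\{\tau\in D:F_C\subset F_\tau\}$ at $x$. The group $G^{\rm der}(\mathbb C)$ acts on the compact dual of $D$. Consider the germ at $(1,x)$ of
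$$N=\{(b,z)\in G^{\rm der}(\mathbb C)\times Z:\ bz\in\pi^{-1}(W^\circ)\}.$$
It is cut out by $\dim X-\dim W$ equations, so $\dim N\ge\dim G^{\rm der}+\Delta_I$. By Lemma 5.2 with $t=0$, its fibre over $b=1$ has dimension at most $\Delta_I$.

Choose $\Delta_I$ holomorphic functions that cut this fibre down to the point $(1,x)$. They cut out a subgerm of $N$ that is finite over $G^{\rm der}(\mathbb C)$ and has dimension at least $\dim G^{\rm der}$. This subgerm maps onto a neighbourhood of $1$. Thus, for all $b$ sufficiently near $1$, the set $bZ$ meets any prescribed neighbourhood of $x$ in $\pi^{-1}(W^\circ)$.

Let $\sigma$ be a period matrix of $A$, and take $b=\rho(a)$ with $a\in{\rm Sp}_{2g}(\mathbb R)$ near $1$. Every $\tau\in bZ$ satisfies
$$F_\tau\supset\rho(a)F_C\supset\rho(a)fF_\sigma=f(aF_\sigma).$$
The filtrations $aF_\sigma$ fill a neighbourhood of $\sigma$ in $\mathbb H_g$. So $f$ deforms. ∎

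## 7. Proofs of Theorems 1 and 3 and Corollary 2

**Lemma 7.1.** *For almost all $s$, the ppav $A_s$ is Hodge generic.*

*Proof.* This argument is standard. Descend $S$ and $\phi$ to a number field $K$. The composite $S\to\mathbb P^k_K\to\mathbb P^k_{\mathbb Q}$ is finite étale over a dense open set $U$. Push the $\ell$-adic Tate module forward to $U$.

By Serre [Se, §10.6], for $t\in U(\mathbb Q)$ outside a thin set, the Galois group at $t$ has the same image on this local system as $\pi_1(U)$. For $s$ above such a $t$, the Galois image on $T_\ell A_s$ then has finite index in the image of $\pi_1(S)$. The Zariski closure of the latter contains ${\rm Sp}_{2g}$, by André's normality theorem [An], since $S$ is Hodge generic of positive dimension.

By Deligne [De2], the connected $\ell$-adic monodromy group of $A_s$ lies in ${\rm MT}(A_s)_{\mathbb Q_\ell}$. So $A_s$ is Hodge generic. Finally, a thin subset of $\mathbb P^k(\mathbb Q)$ has $O(T^{k+1/2}\log T)$ points of height at most $T$ [Se, §13.1]. ∎

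**Lemma 7.2.** *In a definable family of subsets of $\mathbb R^m$, the members with empty interior contain $O(T^{m-1})$ points of $\mathbb Z^m\cap[-T,T]^m$, uniformly.*

*Proof.* Project such a member to $\mathbb R^{m-1}$. By o-minimality the finite fibres have uniformly bounded size. The points with infinite fibre form a definable set with empty interior, which is empty if $m=1$. The claim follows by induction on $m$. ∎

### Proof of Theorems 1 and 3

In the situation of Theorem 1, suppose that $A_s$ is a quotient of $B_v$. Then there is a homomorphism $A_s\to B_v$ with finite kernel. It does not deform, for otherwise all members of $S$ near $s$ would be quotients of fibres.

By Lemma 7.1, both theorems therefore follow from this claim:

> The number of $s\in S(T)$ such that $A_s$ is Hodge generic and has a homomorphism to a fibre of $\mathcal B$ that does not deform is $O(T^k(\log T)^c)$.

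The points of $S(T)$ have bounded degree. They satisfy $h(A_s)\le c\log T$, by the quasi-finiteness of $\phi$ and the comparison of Faltings and Weil heights.

For each $W$ in Proposition 6.2, with its relative dimension $n$, and each integer matrix $f=(f_1,\dots,f_n)$ with blocks of size $2n\times2g$, put
$$\mathcal E_f=\{\pi(\sigma):\ \sigma\in\mathcal F,\ (f\,\Xi_\sigma^{\oplus n},x)\in{\rm Crit}\text{ for some }x\}\subset\mathcal A_g(\mathbb C).$$
These sets belong to finitely many definable families.

By Propositions 6.2 and 5.4, each $s$ in the claim lies in some $\mathcal E_f$ with $f\ne0$ having entries of size at most $c(\log T)^c$. Since $A_s$ is simple, some block $f_j$ has rank $2g$. There are $O((\log T)^c)$ such matrices $f$. We show that for each of them, $S\cap\mathcal E_f$ lies in a countable union of proper subvarieties of $S$.

*For Theorem 1.* At every point of $\mathcal E_f$, the block $f_j$ is a homomorphism with finite kernel to a fibre over $W^\circ$. By Proposition 6.2(i), every member of $\mathcal E_f$ is a quotient of a fibre of $\mathcal B$. The assertion now follows from the hypothesis on $S$.

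*For Theorem 3.* Here $k=\dim\mathcal A_g$. Let $(f\,\Xi_{\sigma_0}^{\oplus n},x)$ be critical, and consider the germ at $(\sigma_0,x)$ of
$$N=\{(\sigma,\tau)\in\mathbb H_g\times\pi^{-1}(W^\circ):\ f(F_\sigma^{\oplus n})\subset F_\tau\}.$$
On $N$, the space $f_j^{-1}(F_\tau)$ contains $F_\sigma$ and meets its own complex conjugate trivially. So it equals $F_\sigma$, and the projection $(\sigma,\tau)\mapsto\tau$ is injective on $N$.

The matrices $f\,\Xi_\sigma^{\oplus n}$ lie in an affine space of dimension at most $k$. Lemma 5.2 with $t=k$ therefore gives $\dim N\le k-1$. Now $N$ is a germ of the scheme of homomorphisms $A^n\to B_w$ over $\mathcal A_g\times W^\circ$. Hence $\mathcal E_f$ lies in the union of the images of those irreducible components of this scheme that have dimension less than $k$. There are countably many of them.

In both cases, the cone in $\mathbb R^{k+1}$ over $\phi(S\cap\mathcal E_f)\cap\mathbb P^k(\mathbb R)$ has empty interior. Lemma 7.2 gives $\#(S(T)\cap\mathcal E_f)=O(T^k)$, uniformly in $f$. Summing over $W$ and $f$ proves the claim. ∎

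### Proof of Corollary 2

Apply Theorem 1 to the universal Jacobian, with level structure, in each genus less than $\gamma_g$. This gives $\gamma(A_s)\ge\gamma_g$ for almost all $s$.

For the converse, the ppavs dominated by a Jacobian of dimension $\gamma_g$ form a countable union of constructible sets, one of which is dense. So every ppav $A$ is the special fibre of a one-parameter family whose geometric generic fibre contains a curve of geometric genus at most $\gamma_g$. A component of the specialization of this curve is a curve in $A$ of geometric genus at most $\gamma_g$.

If $A$ is simple, the Jacobian of the normalization of this curve surjects onto $A$. Hence $\gamma(A)\le\gamma_g$. Almost all $A_s$ are simple by Lemma 7.1. The last assertion of the corollary follows from [Pi]. ∎

## 8. Proof of Theorem 5

We may assume that $V$ is closed. Then $W=V$ is a split variety with one factor, $X=\mathcal A_n$. If $C\subset B_v$ has dimension $r$, the Lagrangians containing $F_C$ form the Lagrangian Grassmannian of $F_C^\perp/F_C$. So $e=\dim\mathcal A_n-\dim\mathcal A_{n-r}$. By hypothesis, every abelian subvariety of dimension $r\ge g$ in a fibre over $W^\circ$ is therefore critical. We show that both sets have finite intersection with $W^\circ$.

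**(a)** Replace $A$ by an isogenous ppav. Proposition 5.4 bounds the degree of $v$ and the height of $B_v$. Finiteness follows from (F).

**(b)** We need two known facts about a CM ppav $A$ of bounded dimension defined over a number field of degree $d$:

1. a period matrix $\sigma\in\mathcal F$ of $A$ has algebraic entries of bounded degree and multiplicative height at most $cd^c$;
2. $h(A)\le cd^c$.

To see these, let $\mathfrak d$ be the absolute discriminant of the centre of ${\rm End}(A)$. Then $\mathfrak d\le cd^c$ by [T2, §5], and the first fact follows from [PT, Theorem 3.1].

For the second, $A$ is isogenous to a product $A_0$ of simple abelian varieties with CM by maximal orders of absolute discriminant at most $\mathfrak d$. We have $h(A_0)\le c\,\mathfrak d^c$ by [T2, §3]. By the theory of complex multiplication, $A_0$ is defined over a field of degree at most $c\,\mathfrak d^c$. The isogeny estimate [MW2] gives an isogeny $A_0\to A$ of degree at most $cd^c$. The second fact now follows from (F).

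Let $v\in W^\circ(\mathbb C)$, and suppose that the largest CM abelian subvariety $C\subset B_v$ has dimension at least $g$. It is critical and has a model over $\overline{\mathbb Q}$, so $v$ is algebraic. With $K$ as in §5, put $N=[K(v):K]$.

The subvariety $C$ is defined over $K(v)$. By Zarhin's trick, $A=(C\times C^\vee)^4$ has a principal polarization over $K(v)$. Also $B_v^A=C$. Proposition 4.2 and the two facts give $h(B_v)\le cN^c$. They also give a pair $(f\,\Xi_\sigma^{\oplus n},x)\in{\rm Crit}$, with $x$ above $v$, whose matrix has algebraic entries of bounded degree and multiplicative height at most $cN^c$.

The same holds for each of the $N$ conjugates of $v$ over $K$. Lemma 5.3, with $P$ the identity and $\varepsilon$ small, gives $N\le cN^{1/2}$. So $N$ and $h(B_v)$ are bounded, and finiteness follows from (F). ∎
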